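\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}

\title[H\"older estimate and Harnack inequality for general convex integrands]{H\"older estimate and Harnack inequality for degenerate fully nonlinear equations modeled on a general convex integrand}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an interior H\"older estimate for nondivergence equations whose measurable coefficients are comparable to $D^2H(Du)$, where $H$ is any even convex $C^2$ integrand satisfying the $\Delta_2$ and $\nabla_2$ conditions. No ellipticity is required of $D^2H$, and the anisotropy of $H$ is unrestricted. We also characterize the integrands for which the Harnack inequality holds. The proofs slide the Legendre transform of $H$ and use no barrier.
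\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This paper develops a Krylov--Safonov theory for equations $a_{ij}(x)D_{ij}u=f(x)$ whose coefficients are only known to satisfy
\[
\lambda D^2H(Du)\le (a_{ij})\le \Lambda D^2H(Du).
\]
Here $n\ge2$, $0<\lambda\le\Lambda$, and we always assume that
\begin{equation}\label{H0}
H\in C^2(\R^n)\text{ is convex},\qquad H(0)=0,\qquad H(\xi)>0\ \text{ for }\xi\ne0.
\end{equation}
Let $\cP_H^-(\xi,X)$ and $\cP_H^+(\xi,X)$ be the minimum and the maximum of $\tr(aX)$ over the symmetric matrices $a$ with $\lambda D^2H(\xi)\le a\le\Lambda D^2H(\xi)$. For $f\ge0$ we consider viscosity solutions of
\begin{equation}\label{PDE}
\begin{cases}
\cP_H^-(Du,D^2u)\le f(x),\\
\cP_H^+(Du,D^2u)\ge -f(x).
\end{cases}
\end{equation}
Our quantitative hypotheses involve the values of $H$ and none of its derivatives. Each result uses some of the following, with a constant $K\ge4$:
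\begin{align}
H(\pm K\xi)&\ge 2K\,H(\xi)&&\text{for all }\xi,\tag{H1}\label{H1}\\
H(2\xi)&\le K\,H(\xi)&&\text{for all }\xi,\tag{H2}\label{H2}\\
H(\zeta)&\ge 2K\,H(\xi)&&\text{whenever }|\zeta|=K|\xi|.\tag{H3}\label{H3}
\end{align}
For even $H$, \eqref{H1} and \eqref{H2} are the $\nabla_2$ and $\Delta_2$ conditions. They then hold as soon as $pH\le\xi\cdot DH\le qH$ for some $1<p\le q<\infty$. They do not compare $H$ on different lines through the origin. Condition \eqref{H3} does, and it implies \eqref{H1}.

Three families of integrands illustrate the setting.
\begin{enumerate}
\item $H(\xi)=\sum_{j=1}^N|\ell_j\cdot\xi|^{p_j}$, where $p_j\ge2$ and $\ell_1,\dots,\ell_N$ span $\R^n$, satisfies \eqref{H1} and \eqref{H2}. The coordinate vectors give the pseudo-$p$-Laplacian and the $(p_i)$-Laplacian. For $N>n$ the variables do not separate in general.
\item The $p$-th power, $p>2$, of a norm that is $C^2$ away from the origin satisfies all three conditions. The unit sphere may have flat faces.
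\item So does every $H$ as in \eqref{H0} with $c|\xi|^p\le H(\xi)\le C|\xi|^p$. Such an $H$ may be affine on open sets accumulating at zero and at infinity, and \eqref{PDE} says nothing where $Du$ lies in these sets.
\end{enumerate}

In divergence form, the basic regularity theory depends on growth alone. Minimizers of functionals with $p$-growth are H\"older continuous and satisfy the Harnack inequality, by work of De Giorgi \cite{DG}, Giaquinta and Giusti \cite{GG}, and DiBenedetto and Trudinger \cite{DT}. Anisotropic growth is much less understood. Minimizers can be unbounded \cite{Gia}, and conditions for boundedness are given in \cite{Cia}. For the $(p_i)$-Laplacian with rough coefficients, the H\"older estimates in \cite{DGV,LS} restrict the exponents.

In nondivergence form, growth gives no pointwise control of $D^2H$, and the extensions of the theorem of Krylov and Safonov \cite{KS} have relied on the particular form of the degeneracy. Operators of $p$-Laplace type were treated by D\'avila, Felmer and Quaas \cite{DFQ} and by Imbert \cite{Imb}. Imbert and Silvestre \cite{IS} and Mooney \cite{Mo15} allowed arbitrary degeneracy on a bounded set of gradients. The closest results are those of Byun and Kim. They proved the Harnack inequality for $H=\sum|\xi_i|^p$, also with a first order term \cite{BK1}, and treated $H=\sum|\xi_i|^{p_i}$ under a condition on the exponents \cite{BK2}. For the related equations with coefficients comparable to $D^2\phi(x)$, the theory of Caffarelli and Guti\'errez \cite{CG} requires an $A_\infty$-type condition on $\det D^2\phi$.

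It is natural to ask whether the Krylov--Safonov estimates, like those of De Giorgi, follow from the growth of $H$ alone. We show that they do. For the H\"older estimate the growth may be arbitrarily anisotropic.

\begin{thm}\label{Main1}
Let $H$ satisfy \eqref{H1}, \eqref{H2} and $K^{-1}\le H\le K$ on $\partial B_1$. Let $u\in C(B_1)$ be a bounded viscosity solution of \eqref{PDE} in $B_1$, with $f$ bounded. Then
\[
\norm{u}_{C^\alpha(B_{1/2})}\le C,
\]
where $\alpha=\alpha(n,\lambda,\Lambda,K)\in(0,1)$, and $C$ depends only on $n,\lambda,\Lambda,K$ and an upper bound for $\norm{u}_{L^\infty(B_1)}+\norm{f}_{L^\infty(B_1)}$.
\end{thm}

The Harnack inequality holds under \eqref{H3} alone, with $L^n$ data. We put
\[
g(s)=\frac1s\max_{|\xi|=s}H(\xi),\qquad s>0.
\]

\begin{thm}\label{Main2}
Let $H$ satisfy \eqref{H3}, and let $u\in C(B_{2r})$ be a nonnegative viscosity solution of \eqref{PDE} in $B_{2r}$. If $s>0$ and $g(s)\ge\norm{f}_{L^n(B_{2r})}$, then
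\[
\sup_{B_r}u\le C\Bigl(\inf_{B_r}u+rs\Bigr),\qquad C=C(n,\lambda,\Lambda,K).
\]
\end{thm}

When $f=0$ we can let $s\to0$. Condition \eqref{H3} is also necessary for the resulting inequality, even without rough coefficients.

\begin{thm}\label{Main3}
Let $H$ satisfy \eqref{H0}. Suppose there is a constant $C_H$ such that $\sup_{B_r}u\le C_H\inf_{B_r}u$ for every $r>0$ and every nonnegative Lipschitz viscosity solution of $\tr(D^2H(Du)D^2u)=0$ in $B_{2r}$. Then \eqref{H3} holds for some $K$.
\end{thm}

Two Liouville theorems follow from these estimates.

\begin{cor}\label{maincor}
Let $u$ be a viscosity solution of \eqref{PDE} in $\R^n$ with $f=0$. Then $u$ is constant if it is bounded and \eqref{H1}, \eqref{H2} hold, or if it is bounded below and \eqref{H3} holds.
\end{cor}

The assumption $H\in C^2$ is only qualitative. For instance, Theorem \ref{Main1} is uniform in $\epsilon\in(0,1]$ for $H=\sum\bigl((\xi_i^2+\epsilon^2)^{p_i/2}-\epsilon^{p_i}\bigr)$ with any $p_i>1$. For $H=\sum|\xi_i|^p$, $p\ge2$, condition \eqref{H3} holds with $K=2n$, so the Harnack constant does not depend on $p$. The exponent in Theorem \ref{Main1} comes from a compactness argument and is not explicit.

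Let us describe the proofs. We use the sliding method of Cabr\'e \cite{Cab} and Savin \cite{Sav}, with the Legendre transform of $H$ in place of the paraboloid. Legendre transforms were used as comparison functions by Cellina \cite{Cel}. The map from contact points to vertices is $x\mapsto x+DH(Du(x))$, and \eqref{PDE} bounds its Jacobian. For $H=\sum|\xi_i|^p$ this computation is due to Byun and Kim \cite{BK1}.

The usual next step is a barrier, whose construction requires information on $D^2H$. (A barrier-free proof for uniformly elliptic equations is given in \cite{Mo19}.) We observe instead that the contact points where $u$ is very small meet each ray in a short segment. Hence a fixed portion of the contact set lies where $u$ takes intermediate values. This gives a nondivergence counterpart of De Giorgi's intermediate value lemma, Proposition \ref{gap}. As in \cite{DG}, we sum it over many levels.

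Under \eqref{H3} the intrinsic balls at all levels are comparable to Euclidean balls, and Theorem \ref{Main2} follows. In general they become arbitrarily eccentric. If the oscillation does not decay, then in a limit the infimum and the supremum are attained at the same point. We show that if this happens along a subspace, then it happens, for another limit, along a larger subspace. To do so we take an inf-convolution in the directions where the intrinsic balls are thin. It allows us to add a quadratic form to $H$ in those directions, which thickens the balls. After at most $n$ steps we reach a contradiction.

Section \ref{sec2} sets up the intrinsic geometry, and Section \ref{sec3} contains the measure estimate. Theorems \ref{Main1}, \ref{Main2} and \ref{Main3} are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}.

\section{Notations and Preliminaries}\label{sec2}

Open Euclidean balls are written $B_r(x_0)$, with $B_r=B_r(0)$. For a subspace $F$, we write $\pi_F$ for the orthogonal projection onto $F$ and $B^F$ for the closed unit ball of $F$. A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda,K$, and $C$ denotes such a constant. The function $f$ is always continuous and nonnegative.

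\begin{defn}
A function $u\in C(\Omega)$ is a \emph{supersolution for $(H,f)$} if $\cP^-_H(D\varphi(x),D^2\varphi(x))\le f(x)$ whenever $\varphi\in C^2$ and $u-\varphi$ has a local minimum at $x\in\Omega$. It is a \emph{viscosity solution} of \eqref{PDE} if, in addition, $-u$ is a supersolution for $(H(-\,\cdot),f)$.
\end{defn}

The second requirement is the second inequality of \eqref{PDE} in the sense of \cite{CIL}. In terms of the Pucci operators of \cite{CC}, we have $\cP_H^\pm(\xi,X)=\mathcal M^\pm_{\lambda,\Lambda}\bigl(D^2H(\xi)^{1/2}XD^2H(\xi)^{1/2}\bigr)$.

\begin{defn}
For $t>0$ we set
\[
S_t=\{H\le t\},\qquad \norm{x}_t=\max_{\xi\in S_t}|\xi\cdot x|,\qquad U_t=\{x:\norm{x}_t\le1\}.
\]
\end{defn}

By \eqref{H0}, $\norm{\cdot}_t$ is a norm, and $\norm{x}_t\to\infty$ as $t\to\infty$ for $x\neq0$. The symmetric convex bodies $hU_t$ are the intrinsic balls at height $h$. Replacing $H$ by $H(-\,\cdot)$ does not affect these bodies, the function $g$, or \eqref{H1}--\eqref{H3}.

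For $m\ge1$, convexity gives $S_t\subset S_{mt}\subset mS_t$. Hence
\begin{equation}\label{mono}
m^{-1}U_t\subset U_{mt}\subset U_t.
\end{equation}
Condition \eqref{H1} gives
\begin{equation}\label{S}
S_{2Kt}\subset KS_t,\qquad -S_t\subset KS_t,
\end{equation}
and \eqref{H2} gives $2S_t\subset S_{Kt}$, so that
\begin{equation}\label{shrink}
U_{Kt}\subset\tfrac12U_t .
\end{equation}

\begin{rmk}\label{scaling}
(Scaling) Let $J$ be an invertible matrix and $h,t>0$. If $u$ is a supersolution for $(H,f)$, then $u(x_0+Jx)/h$ is a supersolution for
\[
\tilde H(\xi)=t^{-1}H(hJ^{-T}\xi),\qquad \tilde f(x)=\frac ht f(x_0+Jx).
\]
Conditions \eqref{H1} and \eqref{H2} are preserved, and $\tilde U_1=J^{-1}(hU_t)$. The particular scaling $u(rx)/r$ preserves both $H$ and the $L^n$ norm of $f$.
\end{rmk}

The function that we slide is the following.

\begin{lem}\label{legendre}
Assume \eqref{H1}. Let $H_\epsilon(\xi)=H(\xi)+\frac\epsilon2|\xi|^2$ and $P(z)=\sup_\xi\,(\xi\cdot z-H_\epsilon(\xi))$. Then $P$ is a nonnegative convex $C^2$ function, $DP=(DH_\epsilon)^{-1}$ and $D^2P\le\epsilon^{-1}I$. For all small $\epsilon>0$ and all integers $j\ge0$,
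\begin{equation}\label{P}
P(z)\ge K^{-1}\norm{z}_1-2\ \text{ for all }z,\qquad P(z)\le (2K)^j\ \text{ if }\norm{z}_1\le2^j .
\end{equation}
\end{lem}

\begin{proof}
The first assertions hold because $H_\epsilon\in C^2$, $H_\epsilon(0)=0$ and $D^2H_\epsilon\ge\epsilon I$. For small $\epsilon$ we have $H_\epsilon\le2$ on $S_1$. By \eqref{S}, $\max_{S_1}\xi\cdot z\ge\norm z_1/K$, and the lower bound follows.

Let $\norm z_1\le2^j$ and $\xi\in\R^n$, and put $m=\max\{1,H(\xi)/(2K)^j\}$. By convexity and \eqref{S}, $\xi\in mK^jS_1$. Thus $\xi\cdot z\le m(2K)^j\le H(\xi)+(2K)^j$.
\end{proof}

\section{Basic measure estimate}\label{sec3}

In this section $H$ satisfies \eqref{H0} and \eqref{H1} only.

\begin{lem}\label{measlem}
There are universal constants $\eta\in(0,1)$, $M\ge K$ and $R\ge5K$ with the following property. Let $h,t>0$ and $W=hU_t$. Let $u\ge0$ be a supersolution for $(H,f)$ in an open set containing $x_0+RW$. Suppose that
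\[
u>\eta h\ \text{ in the interior of }x_0+5KW,\qquad \min_{x_0+5KW}u\le\eta h .
\]
Then
\[
|W|\le C\,\bigl|\{\eta h<u\le Mh\}\cap(x_0+RW)\bigr|+C\Bigl(\frac ht\Bigr)^n\int_{x_0+RW}f^n\,dx .
\]
\end{lem}

\begin{proof}
By Remark \ref{scaling} with $J=hI$, we may take $x_0=0$ and $h=t=1$. We write $U=U_1$ and $\norm\cdot=\norm\cdot_1$. Let $j$ be the least integer with $2^j\ge5K+1$, and set
\[
M=(2K)^j+2,\qquad R=K(M+1)+2 .
\]

\textbf{Step 1: the contact set.}
Let $v(x)=\min_z\bigl(u(z)+|x-z|^2/\tau\bigr)$, where $z$ ranges over a fixed compact neighborhood of $RU$ in the domain of $u$. We use the standard properties of this inf-convolution \cite{CC,CIL}. It is semiconcave, with $D^2v\le(2/\tau)I$. For small $\tau$ we have $0\le v\le u\le v+1$ on $RU$, and
\begin{equation}\label{ae}
\cP_H^-(Dv,D^2v)\le f_\tau\quad\text{a.e. in }RU,
\end{equation}
where $f_\tau\ge0$ and $f_\tau\to f$ uniformly as $\tau\to0$.

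Take $\epsilon\le\tau$ so small that \eqref{P} holds. Let $T$ be the compact set of points at which $v+P(y-\cdot)$ attains its minimum over $RU$, for some $y\in U$. Evaluating at a point of $5KU$ where $u\le\eta$, we see that this minimum is at most $1+(2K)^j=M-1$. So if $x\in T$ corresponds to $y$, then $u(x)\le M$ and $\norm{y-x}\le K(M+1)$. Therefore
\begin{equation}\label{Tin}
T\subset\{u\le M\}\cap(R-1)U .
\end{equation}

\textbf{Step 2: the contact set is large.}
At $x\in T$ the semiconcave function $v$ is touched from below by a $C^2$ function. Hence $v$ is differentiable there and $Dv(x)=DP(y-x)$, that is,
\[
y=\Psi(x):=x+DH_\epsilon(Dv(x)).
\]
Thus $\Psi(T)=U$. Semiconcavity and $D^2P\le\epsilon^{-1}I$ also give
\[
|v(z)-v(x)-Dv(x)\cdot(z-x)|\le\epsilon^{-1}|z-x|^2\qquad\text{for }x\in T,\ z\in RU .
\]
Comparing these expansions at two nearby points of $T$ shows that $Dv$ is Lipschitz on $T$. So $\Psi$ is Lipschitz on $T$.

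Put $\Sigma=D^2H(Dv(x))$ and $\Sigma_\epsilon=\Sigma+\epsilon I$, so that $D^2P(y-x)=\Sigma_\epsilon^{-1}$. By Aleksandrov's theorem and minimality, at almost every $x\in T$ we have
\[
Y:=D^2v+\Sigma_\epsilon^{-1}\ge0,\qquad D\Psi=I+\Sigma_\epsilon D^2v=\Sigma_\epsilon Y .
\]
By \eqref{ae} there is a matrix $a$ with $\lambda\Sigma\le a\le\Lambda\Sigma$ and $\tr(aD^2v)\le f_\tau$. Hence
\[
\lambda\tr(\Sigma Y)\le\tr(aY)\le f_\tau+\Lambda\tr(\Sigma\Sigma_\epsilon^{-1})\le f_\tau+n\Lambda .
\]
Moreover $\epsilon\tr Y\le 2n\epsilon/\tau+n\le3n$. The eigenvalues of $\Sigma_\epsilon Y$ are nonnegative, so
\[
0\le\det D\Psi\le\bigl(\tr(\Sigma_\epsilon Y)/n\bigr)^n\le C_0(1+f_\tau^n),\qquad C_0=C_0(n,\lambda,\Lambda)\ge1 .
\]
The area formula now gives
\begin{equation}\label{area}
|U|\le C_0|T|+C_0\int_{RU}f_\tau^n\,dx .
\end{equation}

\textbf{Step 3: few contact points are low.}
Let $T_0=T\cap\{u\le\eta\}$, and take $x\in T_0$ and $y=\Psi(x)$. By hypothesis $\norm x\ge5K$. Thus \eqref{P} gives $P(y-x)\ge2$ and $P(y)\le1$. For $\theta\in[0,1]$, minimality and the convexity of $P$ give
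\[
v((1-\theta)x)\ge v(x)+P(y-x)-P\bigl((1-\theta)(y-x)+\theta y\bigr)\ge\theta\bigl(P(y-x)-P(y)\bigr)\ge\theta .
\]
So $(1-\theta)x\notin T_0$ when $\theta>\eta$. On each ray from the origin that meets $T_0$, we apply this to the outermost point of $T_0$. In polar coordinates we obtain
\[
|T_0|\le\bigl(1-(1-\eta)^n\bigr)|RU|\le n\eta R^n|U| .
\]
Choose $\eta=(2nC_0R^n)^{-1}$. By \eqref{Tin} and \eqref{area},
\[
\tfrac12|U|\le C_0|\{\eta<u\le M\}\cap RU|+C_0\int_{RU}f_\tau^n\,dx .
\]
Letting $\tau\to0$ proves the lemma.
\end{proof}

We fix these constants $\eta,M,R$ and set $\mu=M/\eta\ge K$. If heights $h_j$ form a geometric sequence of ratio $\mu$ or $1/\mu$, the intervals $(\eta h_j,Mh_j]$ are pairwise disjoint.

\begin{prop}\label{gap}
Let $u\ge0$ be a supersolution for $(H,f)$ in an open set $\Omega$, and let $h,t>0$. Let $A$ be a measurable set such that
\begin{equation}\label{hyp}
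x+RhU_t\subset\Omega\quad\text{and}\quad\min_{x+hU_t}u\le\eta h\qquad\text{for every }x\in A .
\end{equation}
Then
\[
|A\cap\{u>\eta h\}|\le C\,|\Omega\cap\{\eta h<u\le Mh\}|+C\Bigl(\frac ht\Bigr)^n\int_\Omega f^n\,dx .
\]
\end{prop}

\begin{proof}
Let $x\in A$ with $u(x)>\eta h$. The set $Z=\{u\le\eta h\}\cap(x+5KhU_t)$ is compact and nonempty, and $x\notin Z$. The function $s\mapsto\min_{z\in Z}\norm{z-x}_s$ is continuous by \eqref{mono}. It is at most $h$ at $s=t$ and tends to infinity. Hence it equals $5Kh$ at some $s(x)\ge t$. Lemma \ref{measlem} then applies at $x$ with $W_x=hU_{s(x)}\subset hU_t$.

Cover a compact subset $A'$ of $A\cap\{u>\eta h\}$ by finitely many sets $x+RW_x$. The bodies $W_x$ are convex, symmetric and totally ordered by inclusion. Selecting greedily from the largest, we find disjoint sets $x_i+RW_{x_i}$ such that the sets $x_i+3RW_{x_i}$ cover $A'$. Thus $|A'|\le(3R)^n\sum_i|W_{x_i}|$. We add the estimates of Lemma \ref{measlem}, use $s(x_i)\ge t$, and take the supremum over $A'$.
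\end{proof}

\section{Proof of the H\"older estimate}\label{sec4}

In this section all integrands satisfy \eqref{H0}, \eqref{H1} and \eqref{H2}. We call $H$ \emph{normalized} if $\overline B_1\subset U_1\subset\overline B_n$. The main step is the following decay of oscillation.

\begin{prop}\label{decay}
There is a universal $\delta\in(0,1/2]$ with the following property. If $H$ is normalized and $0\le u\le1$ is a viscosity solution of \eqref{PDE} in $B_{1/\delta}$ with $f=\delta$, then $\osc_{B_\delta}u\le1-\delta$.
\end{prop}

Consider normalized integrands $H_k$ and solutions $0\le u_k\le1$ of the corresponding inequalities \eqref{PDE} in $B_{r_k}$, with constant right-hand sides $f_k$. Suppose that $r_k\to\infty$ and $f_k\to0$. On $B_{r_k-1}$ we define
\[
\phi_k(x)=\min_{y\in B_{r_k}}\bigl(u_k(y)+|x-y|\bigr),\qquad \psi_k(x)=\min_{y\in B_{r_k}}\bigl(1-u_k(y)+|x-y|\bigr).
\]
Only points with $|x-y|\le1$ matter here. These functions are $1$-Lipschitz and take values in $[0,1]$. Along a subsequence they converge locally uniformly to functions $\phi$ and $\psi$ on $\R^n$.

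By normalization and \eqref{mono}, we can also arrange that the norms associated with $H_k$ converge, locally uniformly in $(x,t)\in\R^n\times(0,\infty)$, to a family of norms. We call a sequence $(H_k,u_k)$ with all these properties \emph{admissible}. Until Proposition \ref{decay} is proved, $U_t^k$ denotes the bodies of $H_k$, and $U_t$ the unit balls of the limit norms. The latter still satisfy \eqref{mono} and \eqref{shrink}.

The first lemma selects the directions in which $U_t$ is widest, modulo a given subspace.

\begin{lem}\label{flag}
Let $E\ne\R^n$ be a subspace, and let $\rho(t)=\max_{x\in U_t}|\pi_{E^\perp}x|$. There are $c_0\in(0,1]$ and an orthogonal decomposition $\R^n=E\oplus F\oplus G$ with $F\neq\{0\}$ such that the following holds. For all $m\ge1$ and $\gamma>0$, there are arbitrarily small $t_0>0$ with
\begin{equation}\label{flageq}
c_0\rho(t)B^F\subset\pi_FU_t\subset\rho(t)B^F,\qquad\pi_GU_t\subset\gamma\rho(t)B^G\qquad\text{for all }t\in[t_0/m,t_0].
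\end{equation}
\end{lem}

\begin{proof}
Let $V_t=\pi_{E^\perp}U_t/\rho(t)$. Let $\mathcal V$ be the set of Hausdorff limits of $V_t$ along sequences $t\to0$. It is a nonempty compact family of symmetric convex sets of circumradius $1$. Let $d\ge1$ be the least dimension of a member of $\mathcal V$. There is $c_0>0$ such that each $d$-dimensional member contains the ball of radius $2c_0$ in its span. Otherwise a limit of such members would have smaller dimension.

Choose $s_i\to0$ such that $V_{s_i}$ converges to a $d$-dimensional set $V$. Let $F$ be the span of $V$, and let $G=(E\oplus F)^\perp$. If $s_i'\in[s_i/m,s_i]$, then $m^{-1}V_{s_i}\subset V_{s_i'}\subset mV_{s_i}$ by \eqref{mono}. So every subsequential limit of $V_{s_i'}$ spans $F$, and therefore lies between $2c_0B^F$ and $B^F$. Since the sets are convex, \eqref{flageq} holds with $t_0=s_i$ for all large $i$.
\end{proof}

The second lemma thickens the intrinsic balls in the remaining directions.

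\begin{lem}\label{thick}
Let $G$ be a subspace and $h,t,w,\kappa>0$. Define
\[
\tilde H(\xi)=H_k(\xi)+\frac{tw^2}{h^2}|\pi_G\xi|^2,\qquad v(x)=\inf\bigl\{u_k(x+z)+\kappa|z|^2:\ z\in G,\ x+z\in B_{r_k}\bigr\}.
\]
Then $\tilde H$ satisfies \eqref{H0} and \eqref{H1}, and its body $\tilde U_t$ satisfies
\begin{equation}\label{bodies}
\tfrac12W\subset h\tilde U_t\subset2KW,\qquad\text{where }W=hU_t^k+wB^G .
\end{equation}
In $\{|x|<r_k-\kappa^{-1/2}\}$, the function $v$ is a supersolution for $(\tilde H,\ f_k+4n\lambda\kappa tw^2/h^2)$.
\end{lem}

\begin{proof}
Nonnegative quadratic forms satisfy \eqref{H1}, so $\tilde H$ does. Let $S_t$ and $\tilde S_t$ be the sublevel sets of $H_k$ and $\tilde H$. If $\xi\in\tilde S_t$, then $\xi\in S_t$ and $w|\pi_G\xi|\le h$. So the convex set $h\tilde U_t$ contains $hU_t^k$ and $wB^G$, and hence $\frac12W$.

Now let $\xi$ belong to the polar of $W$. Then $w|\pi_G\xi|\le1$. Also $h\xi$ lies in the polar of $U_t^k$, which is $\operatorname{conv}(S_t\cup-S_t)\subset KS_t$. Hence $\tilde H(h\xi/(2K))\le t/2+t/4$. It follows that $|\xi\cdot x|\le2K$ for $x\in h\tilde U_t$, which proves \eqref{bodies}.

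The infimum defining $v(x)$ is attained at some $|z|\le\kappa^{-1/2}$, and $v$ is continuous. Let $\varphi$ touch $v$ from below at $x$. Then $\varphi(\cdot-z)-\kappa|z|^2$ touches $u_k$ from below at $x+z$. So $\tr(aD^2\varphi(x))\le f_k$ for some $a$ between $\lambda D^2H_k$ and $\Lambda D^2H_k$, evaluated at $D\varphi(x)$.

For small $\zeta\in G$ we have $\varphi(x+\zeta)\le u_k(x+z)+\kappa|z-\zeta|^2$, with equality at $\zeta=0$. Thus $\tr(\pi_GD^2\varphi(x))\le2n\kappa$. The matrix $a+2\lambda(tw^2/h^2)\pi_G$ lies between $\lambda D^2\tilde H$ and $\Lambda D^2\tilde H$, and it gives the required inequality.
\end{proof}

Below, $Q_L$ is the cube $[-L,L]^{\dim E}$ in fixed orthonormal coordinates of $E$. A zero-dimensional factor of a product is given measure one.

\begin{lem}\label{spread}
Suppose that $\phi=0$ on a subspace $E\ne\R^n$, and let $F$ be given by Lemma \ref{flag}. Then for every $l>0$, the mean value of $\phi$ over $Q_L\times lB^F\subset E\oplus F$ tends to zero as $L\to\infty$. The same statement holds for $\psi$, with the same $F$.
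\end{lem}

\begin{proof}
\textbf{Step 1: choice of levels.}
Fix an integer $N\ge1$ and a number $w>0$. The function $h(t)=8l/(c_0\rho(t))$ is continuous and nondecreasing, and $h(t/K)\le h(t)/2$ by \eqref{shrink}. Apply Lemma \ref{flag} with $m=K^{\lceil N\log_2\mu\rceil}$ and $\gamma=c_0w/(8l)$, taking $t_0$ so small that $h_0:=h(t_0)\le w$. For $1\le j\le N$ there is $t_j\in[t_0/m,t_0]$ with $h(t_j)=h_j:=\mu^{-j}h_0$. By \eqref{flageq},
\begin{equation}\label{proj}
8lB^F\subset\pi_F(h_jU_{t_j})\subset\frac{8l}{c_0}B^F,\qquad\pi_G(h_jU_{t_j})\subset wB^G .
\end{equation}
Put $W_j=h_jU_{t_j}+wB^G$ and $b=2+24KR/c_0$. Define
\[
A=Q_L\times lB^F\times\tfrac w8B^G,\qquad\Omega=\operatorname{int}\bigl(Q_{2L}\times blB^F\times bwB^G\bigr).
\]
Then $|\Omega|\le(8b)^n|A|$, and $b$ does not depend on $N$, $w$ or $L$. By \eqref{proj}, for all large $L$ we have
\begin{equation}\label{inside}
A+3KRW_j\subset\Omega,\qquad 1\le j\le N.
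\end{equation}
We fix such an $L$.

We also have $A\subset E+\frac14W_j$. Indeed, given $x\in A$, use \eqref{proj} to choose $p\in\frac18h_jU_{t_j}$ with $\pi_Fp=\pi_Fx$. Then $|\pi_G(x-p)|\le w/4$, so
\begin{equation}\label{near}
x-e=p+\pi_G(x-p)\in\tfrac14W_j,\qquad\text{where }e=\pi_E(x-p).
\end{equation}

\textbf{Step 2: the measure estimate.}
Let $k$ be large, depending on all previous choices. Let $v$ be the function of Lemma \ref{thick} with $\kappa=h_N/w^2$. Let $\tilde H_j$ be the integrand of that lemma for $(h,t)=(h_j,t_j)$, and let $\tilde W_j$ be the corresponding body $h_j\tilde U_{t_j}$. The function $v$ does not depend on $j$. It is a nonnegative supersolution in $\Omega$ for each pair $(\tilde H_j,\tilde f_j)$, where
\[
\frac{h_j}{t_j}\tilde f_j=\frac{h_j}{t_j}f_k+4n\lambda\mu^{j-N}.
\]
For large $k$ we thus have $\sum_j(h_j\tilde f_j/t_j)^n\le C$. By \eqref{bodies} and the convergence of the norms, we also have
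\[
\tfrac13W_j\subset\tilde W_j\subset3KW_j .
\]

We check \eqref{hyp} for $v$, $\tilde H_j$, $h_j$ and $t_j$. The inclusion follows from \eqref{inside}. The points $e$ in \eqref{near} lie in a bounded subset of $E$, on which $\phi_k\to0$ uniformly. So for large $k$, independently of $x\in A$, there is $y\in e+\frac1{12}W_j$ with $v(y)\le u_k(y)\le\eta h_j$. By \eqref{near}, $y\in x+\tilde W_j$.

We apply Proposition \ref{gap} for $j=1,\dots,N$ and add the results. The sets $\{\eta h_j<v\le Mh_j\}$ are disjoint, so
\begin{equation}\label{sum}
N\,|A\cap\{v>h_0\}|\le C|\Omega|\le Cb^n|A| .
\end{equation}

\textbf{Step 3: conclusion.}
If $x\in A$ and $v(x)\le h_0$, then $u_k(x+z)\le h_0\le w$ for some $z$ with $|z|\le(h_0/\kappa)^{1/2}=w\mu^{N/2}$. Hence $\phi_k(\pi_{E\oplus F}x)\le3w\mu^{N/2}$. At the other points of $A$ we use $\phi_k\le1$ and \eqref{sum}. Averaging over $A$ and letting $k\to\infty$, we find that for all large $L$ the mean of $\phi$ over $Q_L\times lB^F$ is at most
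\[
3w\mu^{N/2}+Cb^n/N .
\]
This is as small as we wish if we first take $N$ large and then $w$ small.

For $\psi$ we use $1-u_k$ and $H_k(-\,\cdot)$, which has the same bodies $U_t^k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Suppose the statement fails for $\delta=1/k$, for every $k\ge2$. A subsequence of the counterexamples is admissible and has $\phi(0)=\psi(0)=0$. Among all admissible sequences and all subspaces $E$ on which $\phi+\psi$ vanishes, choose a pair with $\dim E$ maximal.

\textbf{Case 1: $E\ne\R^n$.}
Let $l$ be a positive integer. We apply Lemma \ref{spread} with $L$ a large multiple of $l$, and tile $Q_L$ by translates of $Q_l$. This gives $e_l\in E$ with
\[
\int_{(e_l+Q_l)\times lB^F}(\phi+\psi)\le\frac1l .
\]
Choose increasing indices $k_l$ such that $r_{k_l}>|e_l|+l+1$ and $|\phi_{k_l}-\phi|+|\psi_{k_l}-\psi|\le1/l$ on $B_l(e_l)$. A subsequence of $(H_{k_l},u_{k_l}(e_l+\cdot))$ is admissible. Its two limit functions are continuous and nonnegative, and have integral zero over $E\oplus F$. So they vanish on $E\oplus F$, contradicting maximality.

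\textbf{Case 2: $E=\R^n$.}
Fix $N$, and let $h_j=\mu^{-j}/4$ for $1\le j\le N$. Take $t=1$, $A=B_1$ and $\Omega=B_{1+nR}$. Since $\phi_k\to0$ uniformly on $B_1$, \eqref{hyp} holds for $u_k$ and each $h_j$ when $k$ is large. Adding the estimates of Proposition \ref{gap} gives $|B_1\cap\{u_k>1/4\}|\le C/N$. The same argument for $1-u_k$ gives $|B_1\cap\{u_k<3/4\}|\le C/N$. These two sets cover $B_1$, which is impossible for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Now $U_t$ again denotes the bodies of $H$. Let $\omega=1+\osc u$. Suppose that $x_0+\delta^{-1}\omega U_t$ lies in the domain of $u$ and that $\omega\norm f_{L^\infty}\le\delta t$. Fix a universal integer $l$ with $n2^{-l}<\delta^2$, and set
\[
\omega_j=(1-\delta)^j\omega,\qquad t_j=K^{lj}t,\qquad W_j=\delta^{-1}\omega_jU_{t_j}.
\]
We claim that $\osc_{x_0+W_j}u\le\omega_j$. This holds for $j=0$. Assume it for some $j$. By John's theorem there is an invertible $J$ with $J\overline B_1\subset\omega_jU_{t_j}\subset J\overline B_n$. By Remark \ref{scaling}, Proposition \ref{decay} applies to
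\[
x\mapsto\frac{u(x_0+Jx)-\min_{x_0+W_j}u}{\omega_j}.
\]
Hence the oscillation of $u$ on $x_0+JB_\delta$ is at most $\omega_{j+1}$. By \eqref{shrink}, $W_{j+1}\subset2^{-l}W_j\subset JB_\delta$, and the claim follows.

By \eqref{mono}, $W_j\supset\theta^jW_0$ with $\theta=(1-\delta)K^{-l}$. Defining $\alpha$ by $\theta^\alpha=1-\delta$, we obtain
\begin{equation}\label{holder}
|u(x)-u(x_0)|\le2\omega\bigl(\norm{x-x_0}_t/\omega\bigr)^\alpha
\end{equation}
for $x\in x_0+W_0$. For the other points of the domain \eqref{holder} is trivial.

For $x_0\in B_{1/2}$ we choose
\[
t=K^{1+\lceil\log_2(4\omega/\delta)\rceil}+\delta^{-1}\omega\norm f_{L^\infty}.
\]
By \eqref{H2} and $H\le K$ on $\partial B_1$, the set $S_t$ contains $\overline B_{4\omega/\delta}$. Thus $W_0\subset\overline B_{1/4}$, and \eqref{holder} applies. Since $H\ge1/K$ on $\partial B_1$, convexity gives $\norm x_t\le Kt|x|$. The theorem follows.
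\end{proof}

\section{Proof of the Harnack inequality}\label{sec5}

In this section $H$ satisfies \eqref{H3}. We fix $s>0$ such that $g(s)$ bounds the $L^n$ norm of $f$ over its domain. The function $g$ is nondecreasing, and $g(K\sigma)\ge2g(\sigma)$. For $t=\sigma g(\sigma)$ we have $\overline B_\sigma\subset S_t\subset B_{K\sigma}$, and so
\begin{equation}\label{round}
\overline B_{1/(K\sigma)}\subset U_t\subset\overline B_{1/\sigma}.
\end{equation}

\begin{lem}\label{doublem}
Let $\Gamma=1+4KR$, and let $u\ge0$ be a supersolution for $(H,f)$ in $B_{\Gamma r}$. If $|B_r\cap\{u\ge m\}|\ge\frac12|B_r|$, then
\[
m\le C_1\Bigl(\inf_{B_{2r}}u+rs\Bigr),
\]
with a universal constant $C_1\ge2$.
\end{lem}

\begin{proof}
For $j\ge0$ set
\[
\sigma_j=\frac{\mu^j}{\eta r}\Bigl(\inf_{B_{2r}}u+rs\Bigr),\qquad h_j=4Kr\sigma_j,\qquad t_j=\sigma_jg(\sigma_j).
\]
By \eqref{round}, $\overline B_{4r}\subset h_jU_{t_j}\subset\overline B_{4Kr}$. Hence \eqref{hyp} holds with $A=B_r$ and $\Omega=B_{\Gamma r}$. Since $\sigma_j\ge K^js$, we have $(h_j/t_j)\norm f_{L^n}\le4Kr2^{-j}$. Adding the estimates of Proposition \ref{gap} for $j=1,\dots,N$ gives
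\[
N\,|B_r\cap\{u>h_N\}|\le Cr^n .
\]
For a large universal $N$, the set on the left has measure less than $\frac12|B_r|$. Therefore $m\le h_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
We use the point selection argument of \cite{KS}. By scaling and a chain of balls, it is enough to show that
\begin{equation}\label{local}
\sup_{B_{1/2}}u\le C\Bigl(\inf_{B_{1/2}}u+s\Bigr)
\end{equation}
for nonnegative solutions in $B_{2\Gamma+1}$.

Consider concentric balls $B_r(x)\subset B_{\Gamma r}(x)\subset B_1$, and let $m_-$ and $m_+$ be the infimum and the supremum of $u$ on the larger one. One of $u-m_-$ and $m_+-u$ is at least $(m_+-m_-)/2$ on half of $B_r(x)$. Lemma \ref{doublem} gives
\begin{equation}\label{oscil}
\osc_{B_r(x)}u\le\theta\osc_{B_{\Gamma r}(x)}u+rs,\qquad\theta=1-\frac1{2C_1}.
\end{equation}

Let $\beta=\log_2C_1$, and let $x_0$ maximize $(1-|x|)^\beta u(x)$ over $\overline B_1$. We may assume that the maximum is positive, so $d=1-|x_0|>0$. Then $u\le2^\beta u(x_0)$ in $B_{d/2}(x_0)$. Fix a universal $k$ with $\theta^k2^\beta\le1/2$, and put $r=\Gamma^{-k}d/2$. Iterating \eqref{oscil}, we get
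\[
\inf_{B_r(x_0)}u\ge\tfrac12u(x_0)-s .
\]
Choose an integer $l$ with $2\le2^lr<4$. Applying Lemma \ref{doublem} on the balls $B_{2^ir}(x_0)$ for $0\le i<l$, we get
\[
\inf_{B_r(x_0)}u\le C_1^l\Bigl(\inf_{B_{2^lr}(x_0)}u+4s\Bigr)\le\Bigl(\frac4r\Bigr)^\beta\Bigl(\inf_{B_{1/2}}u+4s\Bigr).
\]
Hence $d^\beta u(x_0)\le C(\inf_{B_{1/2}}u+s)$. Since $\sup_{B_{1/2}}u\le2^\beta d^\beta u(x_0)$, this proves \eqref{local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
In the first case, \eqref{holder} holds for every $t>0$, and $\norm{x-x_0}_t\to0$ as $t\to0$ by \eqref{shrink}. In the second case, apply Theorem \ref{Main2} to $u-\inf_{\R^n}u$, let $s\to0$, and then let $r\to\infty$.
\end{proof}

\section{Necessity of the growth condition}\label{sec6}

We now assume the hypotheses of Theorem \ref{Main3}. We need the Hilbert--Haar theorem \cite[Chapter 1]{Giu} in the following form. Let $\Omega$ be an ellipsoid and let $\varphi$ be smooth. For every strictly convex integrand depending only on the gradient, there is a minimizer among the Lipschitz functions equal to $\varphi$ on $\partial\Omega$. It lies between the extreme boundary values, and its Lipschitz constant is bounded in terms of $\Omega$ and $\varphi$ only.

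We apply this to $H+\epsilon|\xi|^2$ and let $\epsilon\to0$. By lower semicontinuity we obtain a Lipschitz minimizer $u$ of $\int_\Omega H(Du)$ with the same bounds. It is a weak solution of $\operatorname{div}DH(Du)=0$.

It is also a viscosity solution. Indeed, suppose that $\chi\in C^2$ touches $u$ strictly from below at the center of a ball in which $\operatorname{div}DH(D\chi)>0$. For small $c>0$, testing with $(\chi+c-u)^+$ in that ball gives
\[
\int_{\{\chi+c>u\}}\bigl(DH(D\chi)-DH(Du)\bigr)\cdot(D\chi-Du)\,dx<0,
\]
which contradicts convexity. Touching from above is treated in the same way.

Fix a smooth function $\vartheta$ with $\vartheta=0$ on $(-\infty,-1]$, $\vartheta=1$ on $[1,\infty)$ and $0\le\vartheta'\le1$. We write $\langle\cdot\rangle$ for the mean value over $\Omega$.

\begin{lem}\label{leak}
There is $\delta=\delta(n,C_H)\in(0,1)$ with the following property. For all unit vectors $e,q$ and all $s>0$, there is an ellipsoid $\Omega$ centered at $0$ such that the above minimizer with data $\varphi(x)=s\vartheta(e\cdot x)$ satisfies $\langle(q\cdot Du)^+\rangle\ge\delta s$.
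\end{lem}

\begin{proof}
Choose a unit vector $\nu$ with $\nu\cdot e\ge1/2$ and $|\nu\cdot q|\le\sqrt3/2$. Either $e$ itself or its rotation by $\pi/3$ in a plane containing $e$ and $q$ will do. Let $\Omega$ have semiaxis $24$ along $\nu$ and $1$ in the orthogonal directions. Its chords parallel to $q$ have length at most $4$.

Let $B^\pm=B_{1/4}(\pm12\nu)$. On those chords that meet $B^+$ we have $e\cdot x\ge1$, so $u=s$ at their endpoints. Likewise $u=0$ at the endpoints of those that meet $B^-$. Integrating along the chords gives
\[
\int_{B^-}u\,dx\le I,\qquad\int_{B^+}(s-u)\,dx\le I,\qquad\text{where }I=\int_\Omega(q\cdot Du)^+dx .
\]
The balls $B_{1/2}(\tau\nu)$ with $|\tau|\le12$ lie in $\Omega$, and $u\ge0$. A Harnack chain gives $\sup_{B^+}u\le C'\inf_{B^-}u$ with $C'=C'(C_H)$. Hence $s|B_{1/4}|\le(1+C')I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
The function $g_-(s)=s^{-1}\min_{|\xi|=s}H(\xi)$ is nondecreasing. Given $s>0$, choose a unit vector $e$ with $H(se)=sg_-(s)$, and put $\sigma=\delta s/2$. For a unit vector $q$, let $u$ be as in Lemma \ref{leak}. Set
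\[
m=\langle e\cdot Du\rangle=\langle e\cdot D\varphi\rangle\in(0,s].
\]
By convexity, $H(D\varphi)\le g_-(s)\,e\cdot D\varphi$. Minimality therefore gives
\begin{equation}\label{energy}
\langle H(Du)\rangle\le g_-(s)\,m .
\end{equation}
We use this with two choices of $q$.

First let $\xi_0$ maximize $H$ on $\{|\xi|=\sigma\}$, and let $q=DH(\xi_0)/|DH(\xi_0)|$. Since $|DH(\xi_0)|\ge g(\sigma)$, convexity gives $H(\xi)\ge g(\sigma)(q\cdot\xi-\sigma)^+$. By Lemma \ref{leak} and \eqref{energy}, $g(\sigma)(\delta s-\sigma)\le sg_-(s)$. That is,
\begin{equation}\label{one}
g_-(s)\ge\tfrac\delta2\,g(\delta s/2).
\end{equation}

Next let $q=-e$. For all $\xi$ we have
\[
H(\xi)\ge g_-(\sigma)(|\xi|-\sigma)\ge g_-(\sigma)\bigl(e\cdot\xi+2(q\cdot\xi)^+-\sigma\bigr).
\]
By Lemma \ref{leak} and \eqref{energy}, $g_-(\sigma)(m+\delta s)\le g_-(s)m$. Since $0<m\le s$,
\begin{equation}\label{two}
g_-(s)\ge(1+\delta)\,g_-(\delta s/2).
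\end{equation}

Choose $j\ge1$ with $(1+\delta)^j\delta/2\ge2$, and let $K=(2/\delta)^{j+1}$. Using \eqref{two} $j$ times and \eqref{one} once, we obtain $g_-(Ks)\ge2g(s)$ for all $s>0$. This is \eqref{H3}.
\end{proof}

\end{document}
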